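\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ch}{\mathcal C}
\newcommand{\M}{\mathcal M_\Lambda}
\newcommand{\aB}{\alpha_{\mathrm B}}
\newcommand{\aP}{\alpha_{\mathrm P}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\setlist[enumerate]{label=\textup{(\roman*)}}
\allowdisplaybreaks[2]
\title[Sharpness of the Evans--Krylov theorem]
{Sharpness of the Evans--Krylov theorem\\ for Bellman and Pucci equations}
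\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For every $n\ge4$ and $0<\alpha<1$, we construct a solution of a Bellman equation with two constant coefficient operators which is homogeneous of degree $2+\alpha$. This gives a negative answer to the $C^{2,1}$ question of Fern\'andez-Real and Ros-Oton, and shows that the Evans--Krylov theorem holds with no exponent depending on the dimension alone. For two operators with ellipticity ratio $\Lambda$, the optimal exponent is comparable to $1/\log\Lambda$ in dimension four and is bounded below in dimension three. For Pucci's equation, $C^{2,1}$ regularity fails in dimension three, and the optimal exponent is exponentially small in the dimension for every $\Lambda>1$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the Bellman equation
\begin{equation}\label{eq:bellman}
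\inf_{A\in\mathcal A}\tr(AD^2u)=0\qquad\text{in }B_1\subset\R^n,
\end{equation}
where $\mathcal A$ is a family of constant symmetric matrices with $I\le A\le\Lambda I$. Solutions are understood in the viscosity sense. The smallest nonlinear case is the equation with two operators,
\begin{equation}\label{eq:two}
\min\{L_1u,L_2u\}=0,\qquad L_iu\coloneqq\tr(A_iD^2u).
\end{equation}
The largest family gives Pucci's equation
\begin{equation}\label{eq:pucci}
\M(D^2u)\coloneqq\sum_{\lambda_i>0}\lambda_i+\Lambda\sum_{\lambda_i<0}\lambda_i=0,
\end{equation}
where $\lambda_1,\ldots,\lambda_n$ are the eigenvalues of $D^2u$.

Equation \eqref{eq:bellman} comes from stochastic control and is the model concave uniformly elliptic equation. By the theorem of Evans~\cite{Evans} and Krylov~\cite{Krylov}, its solutions belong to $C^{2,\gamma}_{\mathrm{loc}}$ for some $\gamma=\gamma(n,\Lambda)>0$; see \cite[Theorem 6.6]{CC}. The proof gives no useful value of $\gamma$. Fern\'andez-Real and Ros-Oton~\cite[Section 4.5]{FR} list two open problems: to find the optimal regularity for \eqref{eq:bellman}, and to decide whether solutions of \eqref{eq:two} are $C^{2,1}$ beyond dimension two.

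Let $\aB(n,\Lambda)$ be the supremum of all $\alpha\in(0,1]$ such that every solution of \eqref{eq:two}, for all $I\le A_1,A_2\le\Lambda I$, belongs to $C^{2,\alpha}_{\mathrm{loc}}(B_1)$. Define $\aP(n,\Lambda)$ in the same way for \eqref{eq:pucci}. We prove three theorems.

\begin{theorem}\label{thm:two}
The following hold for \eqref{eq:two}.
\begin{enumerate}
\item Let $n\ge4$ and $0<\alpha<1$. There are $A_1,A_2$ with $\Lambda\le e^{8/\alpha}$ and a nonzero solution in $\R^n$ which is homogeneous of degree $2+\alpha$. This solution is not $C^{2,\beta}$ at the origin for any $\beta>\alpha$.
\item There is an absolute constant $c>0$ such that, for every $\Lambda\ge2$,
\[
\aB(3,\Lambda)\ge c,\qquad
\frac c{\log\Lambda}\le\aB(4,\Lambda)\le\frac8{\log\Lambda}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:pucci}
The following hold for \eqref{eq:pucci} and \eqref{eq:bellman}.
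\begin{enumerate}
\item For every $\Lambda>1$ there are $C,c>0$ such that $\aP(n,\Lambda)\le Ce^{-cn}$ for all $n$.
\item There is $\Lambda_0>1$ such that $\aP(n,\Lambda)<1$ whenever $n\ge3$ and $1<\Lambda<\Lambda_0$.
\item In the plane, \eqref{eq:bellman} with three suitable operators has a solution which is not $C^{2,1}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:entire}
For every $\beta>0$ there are a real analytic, concave, uniformly elliptic operator $F$ and a nonpolynomial $u\in C^\infty(\R^4)$ such that
\[
F(D^2u)=0,\qquad |u(z)|\le C(1+|z|)^{2+\beta}\qquad\text{in }\R^4.
\]
\end{theorem}

For two operators, Brezis--Evans~\cite{BE} proved $C^{2,\gamma}$ regularity before the general theorem was known. The function $w=L_2u-L_1u$ solves the two-phase problem $L_1w^+=L_2w^-$, whose zero set was studied by Andersson--Mikayelyan~\cite{AM}. In dimension two, Caffarelli--De Silva--Savin~\cite{CDS} proved that $w$ is Lipschitz and that $u\in C^{2,1}$. In dimension at least three, Soave--Terracini~\cite{ST} observed that disjointly supported subsolutions of two different operators can grow sublinearly. The use of a cone which is wide for one operator, and whose complement is wide for the other, comes from their work. Without concavity, solutions need not be $C^2$ \cite{NTV}. We are not aware of earlier solutions of \eqref{eq:two} or \eqref{eq:pucci} which fail to be $C^{2,1}$.

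The operator in Theorem~\ref{thm:entire} is a form of the equation $L_1u\cdot L_2u=1$. For the degenerate planar equation $u_{11}u_{22}=1$, Mooney--Savin~\cite{MS} found an entire solution growing like $|x|^2\log|x|$.

Thus $C^{2,1}$ regularity for \eqref{eq:bellman} fails in every dimension $n\ge2$, and four is the first dimension in which $\aB(n,\Lambda)\to0$ as $\Lambda\to\infty$. We do not decide whether $\aB(3,\Lambda)=1$. Nor do we decide whether the general equation \eqref{eq:bellman} has an exponent independent of $\Lambda$ when $n\le3$.

The proof of Theorem~\ref{thm:entire} follows Li's construction~\cite{Li} of entire solutions of the special Lagrangian equation with critical phase. Li imposes a symmetry group whose invariant quadratics are radial, so that the equation fixes the Hessian at the origin. The maximum principle then gives a sign in each chamber of the group, and Dirichlet solutions with large data are rescaled at the first radius where they depart from the quadratic by a fixed amount. Our homogeneous solutions are constructed directly, with a similar symmetry, to make the Hessian approach its value at the origin slowly. In $\R^{2m}$ we permute two blocks $x,y\in\R^m$ in place of single coordinates. The chamber is then $\{|x|>|y|\}$. For an operator that diffuses mostly in $x$, its complement is a thin neighborhood of $\{x=0\}$, which has zero capacity when $m\ge2$. In dimensions two and three we follow Li in using finite reflection groups, here with a single invariant harmonic cubic.

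In Section~\ref{sec:four}, we construct a homogeneous profile in $\R^4$, then carry out Li's scheme to obtain a limit with this profile at infinity. These give the solutions in Theorems~\ref{thm:two}\textup{(i)} and~\ref{thm:entire}, respectively.

In Section~\ref{sec:lower}, we prove the lower bounds for $\aB$ by averaging over pairs of hyperplanes.

In Section~\ref{sec:pucci}, we treat Pucci's equation in high dimensions. Section~\ref{sec:proofs} completes the proofs, using an integral whose sign is determined in Appendix~\ref{app:sign}.

\section{An entire solution and its profile at infinity}\label{sec:four}

Write $z=(x,y)\in\R^2\times\R^2$ and $S(x,y)\coloneqq(y,x)$, and set
\[
\Ch\coloneqq\{|x|>|y|\},\qquad
L_1\coloneqq\Lambda\Delta_x+\Delta_y,\qquad
L_2\coloneqq\Delta_x+\Lambda\Delta_y.
\]
The first coordinate vector $e_1$ lies in $\Ch$. We call $w$ \textit{odd} if it is invariant under $O(2)\times O(2)$ and $w\circ S=-w$. A continuous odd function vanishes on $\partial\Ch$.

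This section is devoted to the following proposition.
\begin{proposition}\label{prop:four}
Let $0<\alpha<1$. There is $\Lambda\in(1,e^{8/\alpha}]$ with the following properties.
\begin{enumerate}
\item Equation \eqref{eq:two} has a nonzero solution $U\in C^{2,\alpha}_{\mathrm{loc}}(\R^4)$ which is homogeneous of degree $2+\alpha$.
\item For every $\beta\in(\alpha,1)$ there is a nonpolynomial $u\in C^\infty(\R^4)$ with
\[
L_1u>0,\qquad L_1u\cdot L_2u=1,\qquad |u(z)|\le C(1+|z|)^{2+\beta}.
\]
\end{enumerate}
\end{proposition}

We use the Carleson estimate and the boundary Harnack inequality~\cite{CFMS} in the following form. Let $v,\tilde v>0$ solve $\dv(A(z)Dv)=0$ in $\Ch\cap B_{4r}$, where $I\le A(z)\le\Lambda I$, and vanish continuously on $\partial\Ch$. Since $\Ch\cap\partial B_1$ is a smooth connected domain,
\begin{equation}\label{eq:carleson}
v\le Cv(re_1),\qquad
\frac v{\tilde v}\le C\frac{v(re_1)}{\tilde v(re_1)}
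\qquad\text{on }\Ch\cap\partial B_{2r},
\end{equation}
with $C=C(\Lambda)$.

\begin{lemma}\label{lem:profile}
Let $0<\alpha<1$. There are $\Lambda\in(1,e^{8/\alpha}]$ and an $O(2)\times O(2)$-invariant $\phi\in C(\overline\Ch)\cap C^\infty(\overline\Ch\setminus\{0\})$, homogeneous of degree $\alpha$, such that
\begin{equation}\label{eq:profile}
L_1\phi=0,\quad\phi>0\quad\text{in }\Ch,\qquad\phi=0\quad\text{on }\partial\Ch.
\end{equation}
Every solution of \eqref{eq:profile} in $C(\overline\Ch)$ is a multiple of $\phi$.
\end{lemma}
\begin{proof}
Let $d\coloneqq\alpha(\alpha+2)/4\in(\alpha/2,3/4)$, and define
\[
h(s)\coloneqq1-\sum_{k\ge1}c_ks^k,\qquad
c_k\coloneqq\frac dk\prod_{j=1}^{k-1}\Bigl(1-\frac d{j(j+1)}\Bigr).
\]
Since $(k+1)^2c_{k+1}=(k(k+1)-d)c_k$ and $c_1=d$,
\begin{equation}\label{eq:legendre}
s(1-s)h''+(1-2s)h'+dh=0\qquad\text{on }[0,1).
\end{equation}
The product in $c_k$ lies between $1-d$ and $1$, so $\alpha/8\le kc_k\le3/4$. Hence $h$ is strictly decreasing, and
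\[
1-\frac34\log\frac1{1-s}\le h(s)\le1-\frac\alpha8\log\frac1{1-s}.
\]
Thus $h$ has a unique zero $s_0$, with $s_0>1/2$ and $(1-s_0)^{-1}\le e^{8/\alpha}$. Set $\Lambda\coloneqq s_0/(1-s_0)$ and
\[
\phi(x,y)\coloneqq(|x|^2+\Lambda|y|^2)^{\alpha/2}\,
h\Bigl(\frac{\Lambda|y|^2}{|x|^2+\Lambda|y|^2}\Bigr).
\]
In the variables $(x/\sqrt\Lambda,y)$ the operator $L_1$ is the Laplacian, and $L_1\phi=0$ reduces to \eqref{eq:legendre}. The argument of $h$ is less than $s_0$ exactly when $|y|<|x|$. This proves \eqref{eq:profile}.

Let $W$ be another solution of \eqref{eq:profile}. By \eqref{eq:carleson}, the maximum and minimum of $W/\phi$ on each sphere $\Ch\cap\partial B_R$ are comparable. By the maximum principle, they bound $W/\phi$ in $\Ch\cap B_R$. Letting $R\to\infty$, we obtain $c_0\coloneqq\inf_\Ch W/\phi>0$. If $W-c_0\phi\not\equiv0$, then $W-c_0\phi$ also solves \eqref{eq:profile}. The same argument gives $\inf_\Ch(W-c_0\phi)/\phi>0$, a contradiction.
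\end{proof}

Fix $\Lambda$ as in Lemma~\ref{lem:profile}. Let
\[
b(\tau)\coloneqq\frac{\tau+\sqrt{\tau^2+4}}2,\qquad
A(\tau)\coloneqq b'(\tau)A_1+b'(-\tau)A_2.
\]
Then $b(\tau)b(-\tau)=1$ and $b(\tau)-b(-\tau)=\tau$. Moreover, $I\le A(\tau)\le\Lambda I$, $A(-\tau)=SA(\tau)S$, and $A(\tau)\to A_1$ as $\tau\to+\infty$. We consider
\begin{equation}\label{eq:w}
L_1b(w)-L_2b(-w)=\dv(A(w)Dw)=0.
\end{equation}

\begin{lemma}\label{lem:first-radius}
Equation \eqref{eq:w} has a nonzero odd solution $w\in C^\infty(\R^4)$ such that $|w(z)|\le C_\beta(1+|z|)^\beta$ for every $\beta>\alpha$.
\end{lemma}
\begin{proof}
For $t\ge1$, we first solve \eqref{eq:w} in $B_1$ with boundary value $t(|x|^2-|y|^2)$. Given an odd $v\in C(\overline B_1)$ with $|v|\le t$, solve the linear equation $\dv(A(v)Dw)=0$ with this boundary value. The solution is odd by uniqueness, is bounded by $t$, and satisfies a uniform H\"older estimate on $\overline B_1$ \cite[Theorem 8.29]{GT}. By Schauder's fixed point theorem, we obtain an odd solution $w_t$ of \eqref{eq:w}. It is smooth in $B_1$ by the Schauder estimates, and positive in $\Ch\cap B_1$ by the maximum principle.

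Let $M_t(r)\coloneqq\max_{\overline B_r}|w_t|$. By \eqref{eq:carleson}, oddness and the maximum principle,
\begin{equation}\label{eq:doubling}
M_t(2r)\le Cw_t(re_1)\le CM_t(r)\qquad\forall r\le1/4.
\end{equation}
The H\"older estimate for $w_t/t$ at $e_1$ and the Harnack inequality along the axis give $w_t(e_1/2)\ge ct$. Hence $M_t(r)\to\infty$ as $t\to\infty$ for each fixed $r>0$. Since $M_t(0)=0$, there is a first radius $r_t>0$ with $M_t(r_t)=1$, and $r_t\to0$.

The functions $w_t(r_t\,\cdot)$ solve \eqref{eq:w} and are locally uniformly bounded by \eqref{eq:doubling}. A subsequence converges in $C^\infty_{\mathrm{loc}}(\R^4)$ to an odd solution $w$. With $M(r)\coloneqq\max_{\overline B_r}|w|$, we have $M(1)=1$ and $w>0$ in $\Ch$, and \eqref{eq:doubling} holds for $w$ and all $r>0$. Since $w$ is not constant, $M(R)\to\infty$ as $R\to\infty$ by the Liouville theorem for equations in divergence form.

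Now let $R_j\to\infty$ and $W_j\coloneqq w(R_j\,\cdot)/M(R_j)$. By \eqref{eq:doubling} and the De Giorgi--Nash estimate, a subsequence converges locally uniformly and weakly in $H^1_{\mathrm{loc}}$ to an odd function $W$. By \eqref{eq:doubling} and the Harnack inequality, $W>0$ in $\Ch$. Thus $A(w(R_jz))\to A_1$ locally uniformly in $\Ch$, and $W$ solves \eqref{eq:profile}. By Lemma~\ref{lem:profile}, $W$ is homogeneous of degree $\alpha$. Since the sequence $R_j$ was arbitrary, $M(2R)/M(R)\to2^\alpha$ as $R\to\infty$. The growth estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:four}]
\textup{(i)} Let $f_1$ be the extension of $\phi$ by zero, and let $f_2\coloneqq f_1\circ S$. The function $f_1$ is $L_1$-subharmonic, so $L_1f_1$ is a measure. This measure is supported on $\partial\Ch$ and is invariant under $O(2)\times O(2)$. Every orbit in $\partial\Ch$ is mapped to itself by $S$, so the measure is also invariant under $S$. Since $S$ exchanges $L_1$ and $L_2$,
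\begin{equation}\label{eq:compatible}
L_1f_1=L_2f_2\qquad\text{in }\R^4.
\end{equation}
Since $2+\alpha$ is not an integer, $\Delta_{\Sph^3}+(2+\alpha)(4+\alpha)$ is invertible. Hence, after a linear change of variables, we can solve $L_1U=f_2$ with $U$ homogeneous of degree $2+\alpha$. As $f_2$ is locally Lipschitz away from the origin, the Schauder estimates and homogeneity give $U\in C^{2,\alpha}_{\mathrm{loc}}(\R^4)$.

By \eqref{eq:compatible}, $L_1(L_2U-f_1)=0$. An $L_1$-harmonic function in $\R^4$ which is homogeneous of degree $\alpha\in(0,1)$ vanishes. Therefore $L_2U=f_1$, and
\[
\min\{L_1U,L_2U\}=\min\{f_2,f_1\}=0.
\]

\textup{(ii)} Let $w$ be given by Lemma~\ref{lem:first-radius}. There is a smooth $u_0$ with
\[
L_1u_0=b(-w),\qquad|u_0(z)|\le C(1+|z|)^{2+\beta}.
\]
Indeed, integrate $b(-w(\zeta))$ against the fundamental solution $\Gamma(z-\zeta)$, after subtracting its second order Taylor polynomial at $z=0$ when $|\zeta|>1$.

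By \eqref{eq:w}, $h_0\coloneqq L_2u_0-b(w)$ is $L_1$-harmonic. Apply the mean value property with a smooth kernel at scale $R$, and move $L_2$ onto the kernel. This gives $|h_0|\le CR^\beta$ in $B_R$ for $R\ge1$, so $h_0$ is constant. The quadratic $Q\coloneqq\Lambda|y|^2-|x|^2$ satisfies $L_1Q=0$ and $L_2Q=4(\Lambda^2-1)$. Subtracting a multiple of $Q$ from $u_0$, we obtain $u$ with
\[
L_1u=b(-w),\qquad L_2u=b(w).
\]
Thus $L_1u\cdot L_2u=1$. Finally, $L_2u-L_1u=w$ is nonconstant and grows sublinearly, so $u$ is not a polynomial.
\end{proof}

\section{A lower bound in dimensions three and four}\label{sec:lower}

In this section $n\in\{3,4\}$ and $I\le A_1,A_2\le\Lambda I$ are arbitrary. Set $\kappa\coloneqq1$ if $n=3$ and $\kappa\coloneqq2+\log\Lambda$ if $n=4$. We write $\av{g}$ for the mean of $g$ over $\Sph^{n-1}$, and $\av g_\Sigma$ for the mean over a great subsphere $\Sigma$. The constants $c,C$ are absolute, while $C_\Lambda$ may depend on $\Lambda$.

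Our goal is the following estimate.
\begin{proposition}\label{prop:lower}
Every solution of \eqref{eq:two} in $B_1$ belongs to $C^{2,c/\kappa}_{\mathrm{loc}}(B_1)$.
\end{proposition}

The first lemma is the one-phase computation behind the Alt--Caffarelli--Friedman formula~\cite{ACF}.
\begin{lemma}\label{lem:decay}
Let $f\ge0$ be continuous on $\overline B_{2r_0}$ and harmonic in $\{f>0\}$, and let $g_r\coloneqq f(r\,\cdot)|_{\Sph^{n-1}}$. Suppose that $\lambda:(0,r_0)\to[0,1]$ is measurable and $\lambda(r)\av{g_r^2}\le\av{|\nabla g_r|^2}$ for a.e.\ $r$. Then
\[
\av{g_\rho^2}\le C\sup f^2\,\exp\Bigl(-\frac13\int_\rho^{r_0}\lambda(r)\frac{dr}r\Bigr)\qquad\forall\rho\in(0,r_0).
\]
\end{lemma}
\begin{proof}
The function $f$ is subharmonic, belongs to $H^1_{\mathrm{loc}}$, and satisfies $\Delta f^2=2|Df|^2$. Put
\[
m(r)\coloneqq\av{g_r^2},\qquad
E(r)\coloneqq r^2\av{|Df|^2(r\,\cdot)},\qquad
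J\coloneqq m+\frac{rm'}{n-2}.
\]
Then $m'\ge0$ and $(r^{n-1}m')'=2r^{n-3}E$. Hence $J\ge m$, $J(r_0)\le Cm(2r_0)$, and
\[
rJ'=\frac{2E}{n-2}\ge E.
\]
By the Cauchy inequality, $rm'\le m+E$, so $J\le2m+E$. Since $\lambda m\le E$, we obtain $\lambda J\le3E\le3rJ'$ a.e. Integration proves the lemma.
\end{proof}

\begin{lemma}\label{lem:poincare}
Let $I\le A\le\Lambda I$, let $\Pi\subset\R^n$ be a hyperplane through the origin, and let $V\subset\Pi$ be a subspace of dimension $n-2$. Put
\[
\Sigma\coloneqq\Sph^{n-1}\cap A^{-1/2}\Pi,\qquad
\omega(e)\coloneqq\frac{A^{-1/2}e}{|A^{-1/2}e|}.
\]
For a continuous $g\in H^1(\Sigma)$, let $\ell$ be the probability that $g(\omega(e))=0$, where $e$ is uniformly distributed in $V\cap\Sph^{n-1}$. Then
\[
\ell\av{g^2}_\Sigma\le C\kappa\av{|\nabla g|^2}_\Sigma.
\]
\end{lemma}
\begin{proof}
If $n=3$ and $\ell>0$, then $g$ has a zero on the circle $\Sigma$, and Wirtinger's inequality applies.

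Let $n=4$, so that $\Sigma$ is a two-sphere. The map $\omega$ sends $V\cap\Sph^3$ bijectively onto a great circle $\gamma\subset\Sigma$, with derivative at least $\Lambda^{-1/2}$. Thus $g$ vanishes on a fraction at least $\ell\Lambda^{-1/2}$ of $\gamma$. The trace theorem and the embedding $H^{1/2}(\gamma)\subset L^q(\gamma)$, whose norm is at most $C\sqrt q$, give
\[
(\ell\Lambda^{-1/2})^{2/q}\av g_\Sigma^2
\le\|g-\av g_\Sigma\|_{L^q(\gamma)}^2
\le Cq\av{|\nabla g|^2}_\Sigma\qquad\forall q\ge2.
\]
For $q=\kappa$, we have $\Lambda^{1/q}\le e$ and $\ell^{2/q}\ge\ell$. Hence $\ell\av g_\Sigma^2\le C\kappa\av{|\nabla g|^2}_\Sigma$, and we conclude by the Poincar\'e inequality on $\Sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
By the Evans--Krylov theorem, $f_1\coloneqq L_2u$ and $f_2\coloneqq L_1u$ are continuous. They satisfy
\[
f_i\ge0,\qquad f_1f_2=0,\qquad L_1f_1=L_2f_2.
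\]
Hence $L_if_i=0$ in $\{f_i>0\}$, and $f_i\in H^1_{\mathrm{loc}}$. The function $w\coloneqq f_1-f_2$ is a weak solution of $\dv(\tilde ADw)=0$, where $\tilde A=A_1$ on $\{w>0\}$ and $\tilde A=A_2$ elsewhere. By translation and scaling, it suffices to prove that $w$ is H\"older continuous with exponent $c/\kappa$ in $B_{1/2}$. Let $K\coloneqq\sup_{B_{7/8}}|w|$.

Move a zero of $w$ in $B_{3/4}$ to the origin. Set $r_0\coloneqq1/(16\sqrt\Lambda)$ and $g_{i,r}(\theta)\coloneqq f_i(rA_i^{1/2}\theta)$ for $\theta\in\Sph^{n-1}$. Choose independent random hyperplanes $\Pi_1,\Pi_2$ such that each $A_i^{-1/2}\Pi_i$ is uniformly distributed. Then $V\coloneqq\Pi_1\cap\Pi_2$ has dimension $n-2$ almost surely. Let $\Sigma_i$ and $\ell_i(r)$ be given by Lemma~\ref{lem:poincare} for $A_i,\Pi_i,V$ and $g_{i,r}$, and let $p_i(r)$ be the expectation of $\ell_i(r)$.

For a.e.\ $r$, the function $g\coloneqq g_{i,r}$ belongs to $H^1(\Sph^{n-1})$, and almost surely to $H^1(\Sigma_i)$. By Lemma~\ref{lem:poincare},
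\[
\ell_i(r)\av g^2
\le2\ell_i(r)\av{g^2}_{\Sigma_i}+2\av{(g-\av g)^2}_{\Sigma_i}
\le C\kappa\av{|\nabla g|^2}_{\Sigma_i}+2\av{(g-\av g)^2}_{\Sigma_i}.
\]
Taking expectations and using the Poincar\'e inequality on $\Sph^{n-1}$, we obtain
\begin{equation}\label{eq:eigenvalue}
p_i(r)\av{g_{i,r}^2}\le C\kappa\av{|\nabla g_{i,r}|^2}.
\end{equation}

Next, fix a unit vector $e\in V$. For each $s$, one of $f_1(se)$ and $f_2(se)$ vanishes. The value of $g_{i,r}$ at $A_i^{-1/2}e/|A_i^{-1/2}e|$ is $f_i(se)$, where $s/r=|A_i^{-1/2}e|^{-1}\in[1,\sqrt\Lambda]$ does not depend on $r$. Integrating in $r$ and averaging in $e,\Pi_1,\Pi_2$, we find
\begin{equation}\label{eq:cover}
\int_\rho^{r_0}(p_1+p_2)\frac{dr}r\ge\log\frac{r_0}{\sqrt\Lambda\,\rho}.
\end{equation}
Apply Lemma~\ref{lem:decay} to $f_i(A_i^{1/2}\,\cdot)$ with $\lambda=cp_i/\kappa$. By \eqref{eq:eigenvalue} and \eqref{eq:cover},
\[
\av{g_{1,\rho}^2}\av{g_{2,\rho}^2}\le C_\Lambda K^4\rho^{4\alpha_0}\qquad\forall\rho<r_0,
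\]
where $\alpha_0\in(0,1)$ is an absolute constant divided by $\kappa$.

Since $w(0)=0$, the Harnack inequality for $\sup_{B_{2\rho}}f_1-w$ and for $\sup_{B_{2\rho}}f_2+w$ gives
\[
\sup_{B_\rho}|w|\le C_\Lambda\min_{i=1,2}\sup_{B_{2\rho}}f_i.
\]
By subharmonicity, $\sup_{B_{2\rho}}f_i^2\le C\av{g_{i,4\rho}^2}$. Therefore $\sup_{B_\rho}|w|\le C_\Lambda K\rho^{\alpha_0}$ for $\rho<r_0/4$.

This holds at every zero of $w$ in $B_{3/4}$. On each component of $\{w\ne0\}$, the function $w$ is harmonic for $L_1$ or $L_2$. The interior gradient estimate then gives $w\in C^{0,\alpha_0}(B_{1/2})$. Finally, $L_1u=w^-$, and we conclude by the Schauder estimates.
\end{proof}

\section{Pucci's equation in high dimensions}\label{sec:pucci}

Fix $\Lambda>1$, and set
\[
\sigma\coloneqq\frac{1-\Lambda^{-1}}2,\qquad
\alpha_m\coloneqq\frac{m\sigma}{\exp(m\sigma^2/(8\Lambda))-1}.
\]
Here we establish the following.
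\begin{proposition}\label{prop:pucci}
Suppose $m\ge4\Lambda/\sigma$ and $\alpha_m\le1$. For some $\alpha\in(0,\alpha_m]$, equation \eqref{eq:pucci} has a nonzero solution $u\in C^2(\R^{2m})$ which is homogeneous of degree $2+\alpha$.
\end{proposition}

Write $r=|x|$ and $\rho=|y|$ for $x,y\in\R^m$. In the chamber $\rho<r$, the unknown will be the ratio $q$ of $u_r/r$ to $u_\rho/\rho$, as a function of $t=\rho^2/r^2$. The condition $q<1$ is the sign of the angular derivative $ru_\rho-\rho u_r$, as in \cite{Li}.

For $t\in[0,1]$, let $\xi\coloneqq(-\sqrt t,1)/\sqrt{1+t}$. Define $T=T(t,q,\alpha)$ by
\begin{equation}\label{eq:T}
(m-1)\bigl(\min\{q,\Lambda q\}+1\bigr)
+\M\bigl((1+\alpha)\diag(q,1)-T\xi\otimes\xi\bigr)=0.
\end{equation}
The left side decreases in $T$ with slope between $-\Lambda$ and $-1$. At $T=0$ it equals $(m+\alpha)(\min\{q,\Lambda q\}+1)$. Hence $T$ is well defined and continuous, is Lipschitz in $q$, and satisfies
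\begin{equation}\label{eq:T-lower}
T(t,-\Lambda^{-1},\alpha)=0,\qquad
T(t,q,\alpha)\ge\frac m\Lambda(q+\Lambda^{-1})\qquad\forall q\ge-\Lambda^{-1}.
\end{equation}
We consider the equation
\begin{equation}\label{eq:riccati}
2t(1+t)\dot q=\mathcal R(t,q,\alpha)\coloneqq(t+q)T-\alpha q(1+t),\qquad
q(0)=q_*\coloneqq-\frac m{\Lambda(m+\alpha)}.
\end{equation}

\begin{lemma}\label{lem:shooting}
For some $\alpha\in(0,\alpha_m]$, equation \eqref{eq:riccati} has a solution $q\in C^1([0,1])$ which is analytic at $t=0$ and satisfies $q<1$ on $[0,1)$ and $q(1)=1$. Along this solution, $T$ is analytic at $t=0$ and takes the value $\alpha$ there.
\end{lemma}
\begin{proof}
Let $0\le\alpha\le\alpha_m$. For $q$ near $q_*$, we have $T(0,q,\alpha)=(m+\alpha)(\Lambda q+1)$, which equals $\alpha$ at $q_*$. At this point the matrix in \eqref{eq:T} has one negative and one positive eigenvalue. Its trace and determinant are analytic in $(t,q,\alpha,T)$. Hence $T$ and $\mathcal R$ are analytic near $(0,q_*,\alpha)$, and
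\[
\mathcal R(0,q_*,\alpha)=0,\qquad\partial_q\mathcal R(0,q_*,\alpha)=-m<0.
\]
Since $-m/2$ is not a positive integer, the Briot--Bouquet theorem \cite[Section 11.1]{Hille} gives a unique analytic solution near $t=0$. It depends continuously on $\alpha$. For $\alpha=0$ it is $q\equiv-\Lambda^{-1}$.

By \eqref{eq:T-lower}, for $\alpha>0$,
\[
\mathcal R(t,-\Lambda^{-1},\alpha)=\frac{\alpha(1+t)}\Lambda>0,\qquad
\mathcal R(t,1,\alpha)=(1+t)(T-\alpha)>0.
\]
Replace $\mathcal R(t,q,\alpha)$ by $\mathcal R(t,1,\alpha)$ when $q>1$. The solution then extends to $[0,1]$ and depends continuously on $\alpha$. For $\alpha>0$ it stays above $-\Lambda^{-1}$, and it increases strictly once it reaches $1$.

We claim that $q(1)\ge1$ when $\alpha=\alpha_m$. Otherwise $p\coloneqq q+\Lambda^{-1}$ takes values in $(0,2)$. On $[1-\sigma,1]$ we have $t+q\ge\sigma$. Using \eqref{eq:T-lower} and $\alpha\le1\le m\sigma/(4\Lambda)$, we obtain
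\[
2t(1+t)\dot p\ge\Bigl(\frac{m\sigma}\Lambda-2\alpha\Bigr)p+\frac\alpha\Lambda
\ge\frac{m\sigma}{2\Lambda}p+\frac\alpha\Lambda.
\]
Since $2t(1+t)\le4$, integration over $[1-\sigma,1]$ gives
\[
p(1)\ge\frac{2\alpha_m}{m\sigma}\Bigl(\exp\frac{m\sigma^2}{8\Lambda}-1\Bigr)=2,
\]
a contradiction. By continuity, $q(1)=1$ for some $\alpha\in(0,\alpha_m]$. For this $\alpha$, we have $q<1$ on $[0,1)$, so the modification of $\mathcal R$ plays no role.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pucci}]
Take $\alpha$ and $q$ from Lemma~\ref{lem:shooting}. Define $b>0$ by
\[
2t(1+t)\dot b=(\alpha-T)b,\qquad b(0)=1.
\]
Since $T=\alpha$ at $t=0$, the function $b$ is analytic there and belongs to $C^1([0,1])$. With $a\coloneqq qb$ and $\tau\coloneqq Tb$, equation \eqref{eq:riccati} gives
\[
\alpha a+2(1+t)\dot a=\tau=\alpha b-2t(1+t)\dot b.
\]
Let $R\coloneqq(r^2+\rho^2)^{1/2}$ and $t=\rho^2/r^2$. The last identities say that
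\[
\partial_\rho(R^\alpha ra)=R^{\alpha-2}r\rho\,\tau=\partial_r(R^\alpha\rho b).
\]
By Euler's identity, the function
\[
u\coloneqq\frac{R^\alpha(ar^2+b\rho^2)}{2+\alpha},\qquad0\le\rho\le r,
\]
therefore satisfies $u_r=R^\alpha ra$ and $u_\rho=R^\alpha\rho b$.

On $R=1$, the Hessian of $u$ in $(r,\rho)$ has off-diagonal entry $r\rho\tau$ and maps $(r,\rho)$ to $(1+\alpha)(ra,\rho b)$. Hence it equals $(1+\alpha)\diag(a,b)-\tau\xi\otimes\xi$. The other eigenvalues of $D^2u$ in $\R^{2m}$ are $a$ and $b$, each with multiplicity $m-1$. Multiplying \eqref{eq:T} by $b$, we obtain $\M(D^2u)=0$.

Near $\{y=0,\ x\ne0\}$, $u$ is smooth because $a$ and $b$ are analytic at $t=0$. On $\{\rho=r\}$, the normal derivative of $u$ vanishes because $q(1)=1$. Thus the extension $u(x,y)\coloneqq u(y,x)$ is $C^2$ away from the origin, and at the origin by homogeneity. It solves \eqref{eq:pucci} in $\R^{2m}$.
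\end{proof}

\section{Proofs of Theorems~\ref{thm:two}--\ref{thm:entire}}\label{sec:proofs}

A nonzero $C^2$ function which is homogeneous of degree $2+\alpha$, $0<\alpha<1$, has a nonzero Hessian which is homogeneous of degree $\alpha$. It is therefore not $C^{2,\beta}$ at the origin for any $\beta>\alpha$. Every example below passes to higher dimensions by adding variables on which it does not depend.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Part \textup{(i)} follows from Proposition~\ref{prop:four}\textup{(i)}, after adding the Laplacian in the extra variables to $L_1$ and $L_2$. The upper bound in \textup{(ii)} is trivial for $\Lambda\le e^8$. For $\Lambda>e^8$, it follows from \textup{(i)} with $\alpha=8/\log\Lambda$. The lower bounds follow from Proposition~\ref{prop:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entire}]
We may assume $\beta<1$. Apply Proposition~\ref{prop:four}\textup{(ii)} with $\alpha=\beta/2$. The resulting $u$ solves $F(D^2u)=0$ for
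\[
F(M)\coloneqq\tr\bigl((A_1+A_2)M\bigr)-\sqrt{4+\bigl(\tr((A_2-A_1)M)\bigr)^2}.
\]
This operator is analytic and concave. Its derivative is $(1+\theta)A_1+(1-\theta)A_2$ with $|\theta|<1$, so it is uniformly elliptic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pucci}]
Part \textup{(i)} follows from Proposition~\ref{prop:pucci} with $m=\lfloor n/2\rfloor$ for large $n$, and from $\aP\le1$ for the remaining $n$. We prove \textup{(ii)} and \textup{(iii)} in three steps.

\emph{Step 1.} \textit{We perturb an invariant harmonic cubic.}

Let $n\in\{2,3\}$. Let $G\subset O(n)$ be a finite group whose invariant homogeneous harmonic cubics are the multiples of one polynomial $P\ne0$. Let $N$ be a convex function of symmetric matrices, positively homogeneous of degree one and invariant under conjugation by $G$. For small $\eps>0$, we seek a solution of
\begin{equation}\label{eq:perturbed}
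\Delta u=\eps N(D^2u)
\end{equation}
of the form $u(z)=|z|^{3-\delta}(P+\varphi)(z/|z|)$, where $\varphi\in W^{2,4}(\Sph^{n-1})$ is invariant and $\av{P\varphi}=0$. On the unit sphere, \eqref{eq:perturbed} reads
\begin{equation}\label{eq:sphere}
\bigl(\Delta_{\Sph^{n-1}}+3(n+1)\bigr)\varphi-(n+4)\delta P
=\delta(n+4-\delta)\varphi-\delta^2P+\eps N(D^2u).
\end{equation}
By the assumption on $G$, the left side is an isomorphism from the pairs $(\varphi,\delta)$ onto the invariant functions in $L^4$. On the ball of radius $\varrho\le1$, the right side has norm $O(\eps+\varrho^2)$ and Lipschitz constant $O(\eps+\varrho)$. The contraction mapping theorem gives a solution with
\begin{equation}\label{eq:small}
\|\varphi\|_{W^{2,4}}+|\delta|\le C\eps.
\end{equation}
Then $u\in W^{2,4}_{\mathrm{loc}}(\R^n)$ solves \eqref{eq:perturbed} a.e. Since $4>n$, it is a viscosity solution by Bony's maximum principle~\cite{Lions}. Multiplying \eqref{eq:sphere} by $P$ and integrating, we obtain
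\begin{equation}\label{eq:delta}
\delta(n+4-\delta)\av{P^2}=-\eps\av{P\,N(D^2u)}.
\end{equation}
It remains to show that $\delta>0$ in the two cases of interest.

\emph{Step 2.} \textit{We prove \textup{(iii)}.}

Let $v_0,v_1,v_2\in\R^2=\mathbb C$ be the cube roots of unity, let $G$ be the symmetry group of their triangle, and let $P=\operatorname{Re}z^3$. With $N(M)\coloneqq\max_j(-M(v_j,v_j))$, equation \eqref{eq:perturbed} becomes
\[
\min_j(\Delta u+\eps u_{v_jv_j})=0.
\]
On the unit circle, $N(D^2P)=6\max_j(-\cos(\theta+2\pi j/3))$. Replacing $\theta$ by $\theta+\pi$, we compute
\[
\av{P\,N(D^2P)}=-\frac9\pi\int_{-\pi/3}^{\pi/3}\cos3\theta\cos\theta\,d\theta=-\frac{9\sqrt3}{8\pi}<0.
\]
By \eqref{eq:small} and \eqref{eq:delta}, $\delta>0$ for small $\eps$.

\emph{Step 3.} \textit{We prove \textup{(ii)}.}

Let $n=3$ and $P=z_1z_2z_3$. Let $G$ be generated by the permutations of the coordinates and the changes of two signs. With $N(M)\coloneqq\sum_i|\lambda_i(M)|$ and $\eps=(\Lambda-1)/(\Lambda+1)$, equation \eqref{eq:perturbed} is \eqref{eq:pucci}.

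Put $H\coloneqq D^2P$. Since $N(H)$ is even, it is orthogonal to all spherical harmonics of degree three. Hence there is a unique even $v$, homogeneous of degree three, with
\begin{equation}\label{eq:v}
\Delta v=N(H).
\end{equation}
By \eqref{eq:small} and \eqref{eq:delta}, $\delta=O(\eps^2)$. Then \eqref{eq:sphere} gives $\varphi=\eps v+O(\eps^2)$ in $W^{2,4}$, and so
\[
D^2u=H+\eps D^2v+O(\eps^2)\qquad\text{in }L^4(\Sph^2).
\]
The function $N$ is Lipschitz. It is differentiable at every invertible matrix $M$, with gradient $\operatorname{sgn}M$. Since $\det H=2P\ne0$ a.e., dominated convergence gives
\begin{equation}\label{eq:I}
\av{P\,N(D^2u)}=\eps\,\mathcal I+o(\eps),\qquad
\mathcal I\coloneqq\av{P\tr\bigl((\operatorname{sgn}H)D^2v\bigr)}.
\end{equation}
As $\av{P^2}=1/105$, equation \eqref{eq:delta} yields $\delta=-15\,\mathcal I\eps^2+o(\eps^2)$. By Proposition~\ref{prop:sign} below, $\mathcal I<0$. Thus $\delta>0$ for all small $\eps>0$.
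\end{proof}

\appendix
\section{The sign of the integral \texorpdfstring{$\mathcal I$}{I}}\label{app:sign}

All functions below are evaluated on $\Sph^2$, and $\|\cdot\|$ is the $L^2$ norm for the probability measure. Set
\[
p\coloneqq|P|,\qquad
s\coloneqq z_1^2z_2^2+z_2^2z_3^2+z_3^2z_1^2\le\tfrac13,\qquad
Y\coloneqq s-\tfrac15.
\]
Then $Y$ is a spherical harmonic of degree four. The moments of the sphere give
\begin{equation}\label{eq:moments}
\av p=\frac1{4\pi},\quad\av{p^2}=\frac1{105},\quad
\av{ps}=\frac1{16\pi},\quad\av{pY}=\frac1{80\pi},\quad\|Y\|^2=\frac4{525}.
\end{equation}

The characteristic polynomial of $H$ is $\lambda^3-\lambda-2P$. Let $\mu\in[1,2/\sqrt3]$ be the largest absolute value of an eigenvalue, so that $\mu^3-\mu=2p$ and $N(H)=2\mu$. Where $P\ne0$, this eigenvalue has the sign of $P$, and the other two have the opposite sign. If $e$ is its unit eigenvector, then $P\operatorname{sgn}H=p(2e\otimes e-I)$. Hence
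\begin{equation}\label{eq:S}
\mathcal I=\av{p\,\mathcal Sv},\qquad\mathcal Sv\coloneqq2v_{ee}-\Delta v.
\end{equation}

\begin{lemma}\label{lem:low-modes}
Let $V_0\coloneqq|z|^3$ and $V_1\coloneqq|z|^3Y(z/|z|)$. Then
\[
-\frac16\av{p\,\mathcal SV_0}\ge\frac{0.17}{4\pi},\qquad
\frac14\av{p\,\mathcal SV_1}\ge\frac{0.35}{4\pi}.
\]
\end{lemma}
\begin{proof}
By evenness we may assume $P>0$. Put $\nu\coloneqq\mu^2\in[1,4/3]$ and $j\coloneqq1-(e\cdot z)^2\ge0$. Since $\nu-1=2p/\mu$,
\begin{equation}\label{eq:nu}
\sqrt3\,p\le\nu-1\le2p.
\end{equation}
The spectral projection is $e\otimes e=(H^2+\mu H+(\nu-1)I)/(3\nu-1)$. Also $|Hz|^2=4s$ and $z\cdot Hz=6p$. Using $6\mu p=3\nu(\nu-1)$ and $(\nu-1)(4-3\nu)\ge0$, we obtain
\[
j=\frac{5\nu-3\nu^2-4s}{3\nu-1}\ge\frac{2-2(\nu-1)-4s}3\ge\frac{2-4p-4s}3.
\]
Since $D^2V_0=3(I+z\otimes z)$, we have $\mathcal SV_0=-6j$. By \eqref{eq:moments},
\[
\av{pj}\ge\frac1{4\pi}\cdot\frac13\Bigl(1-\frac{16\pi}{105}\Bigr)>\frac{0.17}{4\pi}.
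\]

Next, regard $s$ as a quartic polynomial, so that $V_1=s/|z|-V_0/5$. On the sphere, $Ds=H^2z$ and $D^2s=3H^2-I+z\otimes z$. Therefore
\[
\begin{aligned}
(V_1)_{ee}&=(3\nu-j)-2\nu(1-j)+(2-3j)s-\tfrac35(2-j)\\
&=\nu+2s-\tfrac65+j\bigl(2\nu-\tfrac25-3s\bigr)
\ge\sqrt3\,p+2s-\tfrac15,
\end{aligned}
\]
by \eqref{eq:nu} and $s\le1/3$. Since $\Delta V_1=-8Y$, we conclude from \eqref{eq:moments} that
\[
\frac14\av{p\,\mathcal SV_1}
\ge\frac1{4\pi}\Bigl[\frac12\Bigl(\frac{4\sqrt3\,\pi}{105}+\frac3{10}\Bigr)+\frac1{10}\Bigr]>\frac{0.35}{4\pi}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:sign}
The integral in \eqref{eq:I} satisfies $\mathcal I<0$.
\end{proposition}
\begin{proof}
Write $\mu=a_0+a_1Y+h$, with $h$ orthogonal to $1$ and $Y$. Then $a_0\ge1$. The function $\mu$ is invariant under all permutations and sign changes of the coordinates. The invariant spherical harmonics of degree less than six are spanned by $1$ and $Y$. Hence $h$ contains only degrees $l\ge6$. By \eqref{eq:v},
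\begin{equation}\label{eq:split}
v=\frac{a_0}6V_0-\frac{a_1}4V_1+V_2,\qquad\Delta V_2=2h\quad\text{on }\Sph^2,
\end{equation}
where $V_2$ is homogeneous of degree three and contains only degrees $l\ge6$.

We first estimate $a_1$ and $h$. Since $d\mu/dp=2/(3\mu^2-1)\in[2/3,1]$, we can write $\mu=\frac56p+\eta$, where $\eta$ is a $\frac16$-Lipschitz function of $p$. By \eqref{eq:moments},
\[
\|\eta-\av\eta\|\le\tfrac16\|p-\av p\|<0.0095,\qquad
\frac{\av{pY}}{\|Y\|}>0.0455,\qquad\|Y\|<0.0873,
\]
and
\[
\dist(p,\operatorname{span}\{1,Y\})^2
=\frac1{105}-\frac1{16\pi^2}-\frac{525}{4(80\pi)^2}<(0.0334)^2.
\]
Consequently,
\begin{equation}\label{eq:coefficients}
a_1\ge\frac{\frac56(0.0455)-0.0095}{0.0873}>0.32,\qquad
\|h\|\le\tfrac56(0.0334)+0.0095<0.0374.
\end{equation}

Now let $V=|z|^3g(z/|z|)$ with $\Delta_{\Sph^2}g=-\lambda g$. The radial, mixed and tangential parts of $D^2V$ are $6g$, $2\nabla g$ and $\nabla^2g+3gI$. By Bochner's formula,
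\[
\|D^2V\|^2=(\lambda^2+\lambda+54)\|g\|^2,\qquad
\|\Delta V\|^2=(\lambda-12)^2\|g\|^2.
\]
The ratio of these quantities is at most $31/15$ for $\lambda\ge42$. By rotation invariance, different degrees are orthogonal for both quadratic forms. Hence $\|D^2V_2\|\le2\sqrt{31/15}\,\|h\|$. Since $|2e\otimes e-I|=\sqrt3$, we obtain from \eqref{eq:moments} and \eqref{eq:coefficients}
\[
|\av{p\,\mathcal SV_2}|\le\sqrt3\,\|p\|\,\|D^2V_2\|\le2\sqrt{\frac{31}{525}}\,\|h\|<0.0182.
\]
Combining this with \eqref{eq:S}, \eqref{eq:split} and Lemma~\ref{lem:low-modes}, we conclude that
\[
\mathcal I\le-\frac{0.17+0.35\cdot0.32}{4\pi}+0.0182<-0.004.\qedhere
\]
\end{proof}

\section*{On the use of AI}
This paper was written by a large language model. Its arguments have not been checked by a human referee.

\end{document}
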